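\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.2in,right=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\bA}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\step}[1]{\medskip\noindent\underline{\it #1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Dv}{Div}
\DeclareMathOperator{\tr}{tr}

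\begin{document}

\title[Mixing for the Vlasov--Poisson--Fokker--Planck system]
{Exponential mixing for the three-dimensional Vlasov--Poisson--Fokker--Planck system in a random electric field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the repulsive Vlasov--Poisson--Fokker--Planck system in $\R^3$, confined by a harmonic trap and driven by an electric field that is white in time and coloured in space. We prove that it is globally well posed and has a unique stationary measure, which attracts all solutions exponentially fast. The charge, the collision frequency and the intensity of the noise are arbitrary. The main step is a bound for the distribution function that depends only on the initial energy and entropy. It comes from a De Giorgi iteration in which the gain of integrability is provided by compensated integrability and an interaction Morawetz inequality.
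\end{abstract}

\maketitle

\section{Introduction and main result}

A cloud of charged particles in a harmonic trap, in contact with a heat bath and exposed to a fluctuating electric field, is described by
\begin{equation}\label{vpfp}
df+\big(v\cdot\nabla_xf+(E[f]-x)\cdot\nabla_vf\big)dt+\nabla_vf\circ dW=\nu\dv_v(\nabla_vf+vf)\,dt,\quad f|_{t=0}=f_0 .
\end{equation}
Here $f(t)$ is a probability density in $z=(x,v)\in\R^3\times\R^3$ and $\nu>0$ is the collision frequency. The self-consistent field is
\[
E[f]=-\nabla K*\rho_f,\qquad K(x)=\kappa/|x|,\qquad \rho_f=\int f\,dv,
\]
with $\kappa>0$, so that the particles repel each other. The noise is $W(t,x)=\sum_k\sigma_k(x)W_k(t)$, where the $W_k$ are independent Brownian motions and the vector fields $\sigma_k$ satisfy
\begin{equation}\label{h1}
\sum_k\norm{\sigma_k}_{C^2_b}<\infty .
\end{equation}
We suppose that every electrostatic mode is excited: there are $s$ and $C$ such that for each $\psi\in C_c^\infty(\R^3)$ one can write
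\begin{equation}\label{h2}
\nabla\psi=\sum_kc_k\sigma_k\quad\text{with}\quad\norm{c}_{\ell^2}\le C\norm{\langle x\rangle^s\psi}_{H^s}.
\end{equation}
A typical example is $\sigma_k=\sigma(1+|k|)^{-r}\nabla e_k$, where $(e_k)_{k\in\mathbb N^3}$ are the Hermite functions, $r\ge5$ and $\sigma\neq0$.

Without noise the system is well understood. Global smooth solutions in three dimensions were constructed by Bouchut \cite{B93}, following the propagation of moments of Lions--Perthame \cite{LP}, and the smoothing effect is proved in \cite{B95}. The free energy decreases, and Bouchut--Dolbeault \cite{BD} deduced that solutions converge to the unique equilibrium
\begin{equation}\label{equi}
f_\infty=c\exp\big(-|z|^2/2-K*\rho_{f_\infty}\big).
\end{equation}
We refer to H\'erau--Thomann \cite{HT} for exponential rates at weak coupling, and to the recent preprint \cite{chaos} for uniform-in-time propagation of chaos.

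The noise keeps the system out of equilibrium, and the natural object is then a stationary measure. For the two-dimensional Navier--Stokes equations its uniqueness and mixing properties are classical, see E--Mattingly--Sinai \cite{EMS}, Hairer--Mattingly \cite{HM} and the book of Kuksin--Shirikyan \cite{KS}. Much less is known in kinetic theory. De Moor--Rodrigues--Vovelle \cite{DRV} proved exponential mixing for the linear equation, without $E[f]$, on the torus and for small noise, and they pointed out that the nonlinear problem lay well beyond their analysis. Bedrossian--Papathanasiou \cite{BP}, motivated by plasma turbulence, began the study of the nonlinear system and obtained local well-posedness and hypoelliptic smoothing on the torus. For first order mean field equations with common noise and regular interactions, uniqueness of the stationary measure has been studied by Delarue--Maillet--Tanr\'e \cite{DMT} and Gess--Gvalani--Martini \cite{GGM}. In this paper we treat the Coulomb interaction in the physical dimension.

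The main difficulty is that friction compresses phase space. The maximum principle only gives
\begin{equation}\label{max}
\norm{f(t)}_\infty\le e^{3\nu t}\norm{f_0}_\infty ,
\end{equation}
and the usual three-dimensional estimates for the field all depend on $\norm f_\infty$. The energy gives $E\in L^2$, which is far from what the kinetic De Giorgi theory \cite{GIMV} requires. So one has to exclude that a small part of the mass becomes more and more concentrated, held together by the field of the rest.

We solve \eqref{vpfp} path by path. Given a force $F(t,x)$, consider
\begin{equation}\label{lin}
\partial_th+v\cdot\nabla_xh+(F-x+\partial_tW)\cdot\nabla_vh=\nu\dv_v(\nabla_vh+vh).
\end{equation}
Write $W=a+\int_0^tu$ and set $p=v-a(t,x)$. In the variables $(x,p)$, keeping the letter $h$, the equation becomes
\begin{equation}\label{linp}
\begin{gathered}
\partial_th+\dv_x(vh)+\dv_p(Gh)=\nu\Delta_ph,\\
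v=p+a,\qquad G=F-x-\nu v+u-(v\cdot\nabla)a .
\end{gathered}
\end{equation}
No time derivative of $a$ appears, and the field $(v,G)$ has divergence $-3\nu$.

\begin{definition}
Let $\cX$ be the set of probability densities on $\R^6$ such that
\[
|f|_\cX=\norm f_\infty+\int\langle z\rangle^{24}f\,dz<\infty,
\]
with the topology of $L^1$. A solution of \eqref{vpfp} is a continuous curve in $\cX$, with $|f(t)|_\cX$ locally bounded and $\nabla_vf\in L^2_{\rm loc}([0,\infty);L^2)$, that satisfies \eqref{linp} in the sense of distributions with $F=E[f]$, $a=W$ and $u=0$.
\end{definition}

Other decompositions of $W$ give the same notion. These solutions are limits of the classical solutions driven by smooth approximations of $W$, in agreement with the Stratonovich notation in \eqref{vpfp}. Our main result is the following.

\begin{theorem}\label{main}
Let $\nu,\kappa>0$ and assume \eqref{h1} and \eqref{h2}. For every $f_0\in\cX$ the problem \eqref{vpfp} has almost surely a unique global solution. The resulting Markov process has exactly one stationary probability measure $\pi$ on $\cX$. Moreover there are $c,C>0$ such that $\int(|f|_\cX+\norm f_{H^1})^c\,d\pi<\infty$ and
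\[
\Big|\EE\,\varphi(f(t))-\int\varphi\,d\pi\Big|\le Ce^{-ct}|f_0|_\cX^C
\]
for all $f_0\in\cX$, all $t\geq0$ and all $\varphi:\cX\to\R$ that are $1$-Lipschitz for the $L^1$ distance.
\end{theorem}

\begin{remark}
The key to the proof is Theorem \ref{quiet}. It says that after a long enough period of weak noise, $\norm f_\infty$ is bounded in terms of the initial energy and entropy alone. Such periods recur, and this offsets the growth in \eqref{max}.
\end{remark}

\begin{remark}
Several tools are borrowed. Compensated integrability, and its use with the positive stress tensor of a repulsive force, are due to Serre \cite{S18,S19}. It was combined with a De Giorgi iteration by Serre--Silvestre \cite{SS} for the Burgers equation. Interaction Morawetz inequalities come from the Schr\"odinger and Hartree equations \cite{CKSTT,GV}. In the last section we follow the generalized coupling method and the weak Harris theorem of \cite{HMS,BKS}.
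\end{remark}

\begin{remark}
We do not treat noise with finitely many modes, since our coupling needs arbitrarily high frequencies. We do not treat the periodic box either. There the right-hand side of \eqref{ci} would contain the energy in place of the momentum, and our iteration would not close.
\end{remark}

\medskip
\noindent{\bf Notations}. We write $\norm\cdot_q$ for Lebesgue norms. The sign $\int$ denotes integration at fixed time in all remaining variables, and $\iint$ means $\int_0^1dt\int$. Constants $c,C>0$, which may also occur as exponents, and the constants in $\lesssim$ depend on $\nu,\kappa$ and $(\sigma_k)$. We set
\[
\cC(h)=\frac12\int\rho_h\,K*\rho_h\approx\norm{E[h]}_2^2,\qquad
\cE(f)=1+\frac12\int|z|^2f+\cC(f),\qquad H(f)=\int f\log f .
\]
On a unit time interval, $[W]$ is the H\"older seminorm of order $9/20$ of $W$ with values in $C_b^2$, and $\omega=1+[W]$. We write $[W]_j,\omega_j$ for the interval $[j,j+1]$, and $\Omega_n=\max_{j<n}\omega_j$. By \eqref{h1} the $[W]_j$ are i.i.d., have finite moments of all orders, and are arbitrarily small with positive probability. Given $0<\eta\le1$, piecewise linear interpolation with step $\approx(\eta/\omega)^{20/9}$ gives a decomposition of $W$ on $[0,1]$ with
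\begin{equation}\label{dec}
a(0)=a(1)=0,\qquad\norm{a(t)}_{C_b^2}\le\eta,\qquad\norm{u(t)}_{C_b^2}\lesssim\omega^3\eta^{-11/9}.
\end{equation}
In the variables $(x,p)$ we write $\cD=\partial_t+v\cdot\nabla_x+G\cdot\nabla_p$. The a priori estimates are proved for Schwartz data and for paths that are smooth in $x$ and piecewise smooth in $t$. They extend to all solutions by Proposition \ref{wp}.

\section{Dispersive estimates for the Cauchy problem}

The estimates for solutions in this section do not involve $\norm f_\infty$.

\subsection{Some facts on compensated integrability}

We consider tensors on $\R^4=\R_t\times\R^3_x$. The divergence is taken row by row, and $\norm\cdot$ is the total mass of a measure.

\begin{theorem}[Serre \cite{S18,S19}]\label{serre}
Let $\bA\in L^1(\R^4)$ be a field of symmetric nonnegative $4\times4$ matrices such that $\Dv\bA$ is a finite measure. Then $\int_{\R^4}(\det\bA)^{1/3}\le C\norm{\Dv\bA}^{4/3}$.
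\end{theorem}

White noise is not a measure, so we need the following variant.

\begin{lemma}\label{rough}
Let $\bA$ be as above and supported in $0\le t\le1$. Suppose that $\Dv\bA=(s_0,\ \bA_{00}\partial_ta+s_1)$, where $\norm{a(t)}_{C_b^2}\le\eta\le1$. Then
\[
\iint(\det\bA)^{1/3}\lesssim\norm{s_0}^{1/3}\mathfrak s,\qquad\mathfrak s=\norm{s_1}+\eta\norm{s_0}+\eta\iint\tr\bA .
\]
\end{lemma}

\begin{proof}
Let $X$ solve $\partial_tX+a\cdot\nabla X=0$ with $X(0,x)=x$. Then $\nabla X$ and its inverse are bounded, and $|\nabla^2X|+|\partial_tX|+|\nabla\partial_tX|\lesssim\eta$. For $\lambda>0$ put $\Xi=(\lambda t,X)$ and define $\bA'$ by $\bA'\circ\Xi=D\Xi\,\bA\,D\Xi^T/\det D\Xi$. A change of variables in the weak formulation shows that $\Dv\bA'$ is the image under $\Xi$ of the measure $D\Xi\,\Dv\bA+D^2\Xi:\bA$. Its time component is $\lambda s_0$. In the space components, $\partial_ta$ occurs only through
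\[
\bA_{00}(\partial_ta\cdot\nabla X+\partial_t^2X)=-\bA_{00}\,a\cdot\nabla\partial_tX,
\]
so their mass is $O(\mathfrak s)$. Theorem \ref{serre} gives $\lambda^{1/3}\iint(\det\bA)^{1/3}\lesssim(\lambda\norm{s_0}+\mathfrak s)^{4/3}$, and we take $\lambda=\mathfrak s/\norm{s_0}$.
\end{proof}

For $h\ge0$ we define
\[
\bA_h=\int(1,v)\otimes(1,v)\,h\,dv,\qquad\Theta_h=(\det\bA_h)^{1/3},\qquad I_h=\int\frac{|\nabla_vh|^2}h\,dv,
\]
\[
\cT(h)=\int\frac{\rho_h(x_1)\rho_h(x_2)\rho_h(x_3)}{\operatorname{diam}\{x_1,x_2,x_3\}^2}\,dx_1dx_2dx_3 .
\]
Note that $\Theta_h$ increases with $h$ and is invariant under translations in $v$.

\begin{lemma}
If $h\ge0$ has mass at most $m$, then
\begin{equation}\label{pt}
\rho_h^2\lesssim\norm h_\infty^{2/3}\Theta_h,\qquad\rho_h^{7/6}\le(\Theta_hI_h)^{1/2},\qquad\int h^{17/15}dv\lesssim\Theta_h^{2/5}I_h^{3/5},
\end{equation}
\begin{equation}\label{coul}
\cC(h)\lesssim m^{4/13}\Big(\int\rho_h^{7/6}\Big)^{6/13}\cT(h)^{5/13}.
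\end{equation}
\end{lemma}

\begin{proof}
Write $\rho=\rho_h$ and let $\Sigma$ be the covariance matrix of $h(x,\cdot)/\rho$, so that $\det\bA_h=\rho^4\det\Sigma$. Chebyshev's inequality gives $\rho\lesssim\norm h_\infty(\det\Sigma)^{1/2}$, which is the first bound. By the Cram\'er--Rao inequality every eigenvalue of $\Sigma$ is at least $\rho/I_h$, which is the second. The third follows from the second and the Gagliardo--Nirenberg inequality $\int h^{17/15}dv\lesssim\rho^{14/15}I_h^{1/5}$.

Let $\mu_r(x)=\int_{|y-x|<r}\rho(y)\,dy$. Then $\int\rho\mu_r^{1/6}\lesssim r^{1/2}\int\rho^{7/6}$ and $\int\rho\mu_r^2\le4r^2\cT(h)$. Hence, by H\"older's inequality,
\[
\int\rho\mu_r\lesssim\min\Big\{m^2,\ r^{13/11}\Big(\int\rho^{7/6}\Big)^{6/11}\cT(h)^{5/11}\Big\}.
\]
Integrating against $r^{-2}dr$ we obtain \eqref{coul}.
\end{proof}

\subsection{Estimates for a part of the distribution}

We first treat the force as an error term and allow a cutoff in phase space.

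\begin{lemma}\label{loc}
Let $g\ge0$ solve \eqref{lin} on $[0,1]$ with an additional source $\varsigma$. Fix a decomposition \eqref{dec} and a cutoff $0\le\chi(t,x,p)\le1$. Let $(\bar x,\bar v)(t)$ solve $\dot{\bar x}=\bar v$, $\dot{\bar v}=-\bar x-\nu\bar v$, and put $x'=x-\bar x$, $v'=v-\bar v$. Then
\[
\iint\Theta_{\chi g}\lesssim\mathfrak m^{1/3}(\mathfrak m+\mathfrak p),
\]
where $\mathfrak m=\int\chi g|_{t=0}+\iint\mathfrak b$ with $\mathfrak b=(|\cD\chi|+|\Delta_p\chi|)g+\chi|\varsigma|$, and
\[
\mathfrak p=\sum_{t=0,1}\int|v'|\chi g+\iint\Big(|v'|\mathfrak b+|\nabla_p\chi|g+\big(|F|+|x'|+|v'|+|u|+\eta|\bar v|+\eta|v'|^2\big)\chi g\Big).
\]
\end{lemma}

\begin{proof}
The function $\chi g$ solves \eqref{lin} with source $(\cD\chi+\nu\Delta_p\chi)g+\chi\varsigma-2\nu\dv_v(g\nabla_p\chi)$. In particular its mass is $O(\mathfrak m)$ at all times. In the variables $(x',v')$ the total force is
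\[
F-x'-\nu v'+u-(\bar v\cdot\nabla)a+\partial_ta',\qquad a'(t,x')=a(t,x'+\bar x).
\]
Integrate the equation against $1$ and $v'$, and apply Lemma \ref{rough} in these variables to $\mathbf 1_{[0,1]}(t)\bA_{\chi g}$ and $a'$.
\end{proof}

The force that a part of the distribution exerts on itself need not be treated as an error, because it is repulsive.

\begin{proposition}\label{part}
Let $f$ solve \eqref{vpfp} with $\cE(f(t))\le\cE_*$ on $[0,1]$. Let $0\le h\le f$ solve \eqref{lin} with $F=E[f]$ and have mass at most $m\le1$. Put $J=\iint\rho_h|E[f-h]|$. Then
\begin{align}
\iint\Theta_h&\lesssim m^{1/3}\big(\omega^3m^{9/20}\cE_*^{11/20}+J\big),\label{ci}\\
\int_0^1\cT(h)\,dt&\lesssim m\big(\omega^3m^{1/2}\cE_*^{1/2}+J\big).\label{mor}
\end{align}
\end{proposition}

\begin{proof}
Define a nonnegative symmetric tensor $S$ by
\[
\int S\psi=\frac\kappa2\int\frac{(x-y)\otimes(x-y)}{|x-y|^3}\Big(\int_0^1\psi(y+\theta(x-y))\,d\theta\Big)\rho_h(x)\rho_h(y)\,dxdy .
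\]
Then $\rho_hE[h]=-\Dv S$ and $\int\tr S=\cC(h)\le\cE_*$. Apply Lemma \ref{rough} to $\mathbf 1_{[0,1]}(\bA_h+\operatorname{diag}(0,S))$, whose determinant is at least $\det\bA_h$. We have $\norm{s_0}\le2m$, and $s_1$ consists of the momenta at $t=0,1$ and of $\int(E[f-h]-x-\nu v+u)h\,dv$. Thus
\[
\mathfrak s\lesssim(m\cE_*)^{1/2}+J+\omega^3\eta^{-11/9}m+\eta\,\cE_* .
\]
The choice $\eta=(m/\cE_*)^{9/20}$ gives \eqref{ci}.

For \eqref{mor} take $\eta=1$, put $e(x)=x/|x|$, and consider
\[
\mathcal M=\int e(x_1-x_2)\cdot(p_1-p_2)\,h(x_1,p_1)h(x_2,p_2),\qquad|\mathcal M|\lesssim m(m\cE_*)^{1/2}.
\]
In $\dot{\mathcal M}$ the diffusion contributes nothing. Transport contributes the integral of
\[
(v_1-v_2)\cdot\nabla e(x_1-x_2)(p_1-p_2)\ge-C|p_1-p_2|,
\]
since $0\le\nabla e(x)\le1/|x|$ and $a$ is Lipschitz. The force $G-E[h]$ contributes a term whose time integral is bounded by the right-hand side of \eqref{mor}. After symmetrization, $E[h]$ contributes the integral against $\rho_h^{\otimes3}$ of
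\[
\kappa\big(e(x_1-x_2)-e(x_3-x_2)\big)\cdot\frac{x_1-x_3}{|x_1-x_3|^3}
=\kappa(1-\cos\theta)\frac{|x_1-x_2|+|x_3-x_2|}{|x_1-x_3|^3},
\]
where $\theta$ is the angle of the triangle at $x_2$. This is nonnegative. It is at least $\kappa/(2|x_1-x_3|^2)$ when $x_1x_3$ is the longest side, for then $\theta\ge\pi/3$. So this contribution is at least $\kappa\cT(h)/6$, and \eqref{mor} follows.
\end{proof}

\subsection{Dissipation of energy and entropy}

Let $\eps_0=\min\{\nu,1\}/2$ and
\[
q(x,p)=\tfrac12(|x|^2+|p|^2)+\eps_0\big(x\cdot p+\tfrac\nu2|x|^2\big),\qquad w=(1+q)^{1/2}\approx\langle z\rangle .
\]
The derivative of $q$ along $(p,-x-\nu p)$ is $-(\nu-\eps_0)|p|^2-\eps_0|x|^2$. So if we use \eqref{dec} with a small fixed $\eta=\eta_0$, then for $k\ge1$
\begin{equation}\label{drift}
\begin{gathered}
\cD q\le-cq+F\cdot(p+\eps_0x)+C\omega^3w,\\
(\cD+\nu\Delta_p)w^k\le-cw^k+C_k(|F|+\omega^3)w^{k-1}.
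\end{gathered}
\end{equation}
Recall that $p=v$ at integer times. Put $L(f)=\int qf+\cC(f)$ and $Y(f)=1+L(f)+H(f)_+$, so that $Y\approx\cE+H_+$.

\begin{proposition}\label{Y}
There is $\lambda<1$ such that every solution satisfies
\[
Y(f(1))\le\lambda Y(f_0)+C\omega^C,\qquad\sup_{0\le t\le1}Y(f(t))+\iint f^{17/15}\le C\big(\omega Y(f_0)\big)^C .
\]
\end{proposition}

\begin{proof}
Write $Y=Y(f_0)$ and $E=E[f]$. We have $\dot\cC=-\int E\cdot vf$. By symmetrization, $\int x\cdot E\rho_f=\cC$ and $|\int a\cdot E\rho_f|\le\norm{\nabla a}_\infty\cC$. Hence \eqref{drift} gives
\begin{equation}\label{L}
\dot L\le-cL+C\cC+C\omega^6 ,
\end{equation}
and in particular $\cE\lesssim\omega^6Y$ on $[0,1]$. Since $\dot H=3\nu-\nu\int I_f$ and $H\ge-C\cE$, we also have $\iint I_f\lesssim\omega^6Y$. Proposition \ref{part} with $h=f$ gives
\[
\iint\Theta_f\lesssim\omega^CY^{11/20},\qquad\int_0^1\cT(f)\,dt\lesssim\omega^CY^{1/2}.
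\]
Thus \eqref{pt} and \eqref{coul} yield $\iint f^{17/15}\lesssim\omega^CY$ and $\int_0^1\cC\,dt\lesssim\omega^CY^{11/20}$. By \eqref{L},
\[
L(f(1))\le e^{-c}L(f_0)+C\omega^CY^{11/20}.
\]
By Jensen's inequality $H(f)\le\frac{15}2\log\int f^{17/15}$. As $\dot H\le3\nu$, it follows that $H(f(1))\le C+C\log(\omega Y)$. We conclude by Young's inequality.
\end{proof}

\section{Boundedness after a period of weak noise}

The aim of this section is the following result.

\begin{theorem}\label{quiet}
For every $R$ there are an integer $T$ and constants $\delta,C_R>0$ such that, if $Y(f_0)\le R$ and $[W]_j\le\delta$ for $0\le j<T$, then $\norm{f(T)}_\infty\le C_R$.
\end{theorem}

It rests on an $\eps$-regularity statement. For $h\ge0$ put $\cU(h)=\int h(1+\log_+h)$.

\begin{proposition}\label{eps}
For $B,R\ge1$ there is $U_0>0$ with the following property. Suppose that $\cE(f(t))\le R$ on $[0,2]$ and $[W]\le2$ on all unit subintervals of $[0,2]$. If $\cU((f_0-B)_+)\le U_0$, then $f(t)\le e^{3\nu t}(B+1)$ for $t\ge1$.
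\end{proposition}

\begin{proof}
Constants in this proof depend on $B$ and $R$. Suppose that at some time in $[0,1]$, which we call $0$, we have $f=f^\flat+h$ with
\[
0\le f^\flat\le e^{3\nu}(B+1),\qquad h\ge0,\qquad\cU(h)\le U .
\]
Let both parts evolve by \eqref{lin} with $F=E[f]$. They remain nonnegative, their sum is $f$, and $f^\flat\lesssim1$. We claim that, for $U$ small enough,
\begin{equation}\label{gain}
\int_0^1\cU\big(h\,\mathbf 1_{\{h>m^{1/90}\}}\big)\,dt\le U^{1+1/500},\qquad\text{where }m=U\log(1/U).
\end{equation}
The mass of $h$ is at most $U\le m$. Comparing $h$ with $U^4e^{-U|z|^2}$ gives $H(h)\ge-Cm$, and $\frac d{dt}H(h)=3\nu\int h-\nu\int I_h$. Hence
\begin{equation}\label{fish}
\iint I_h\lesssim m .
\end{equation}

\step{Step 1 (Very large values of $h$).} By \eqref{pt} and by \eqref{ci} applied to $f$,
\begin{equation}\label{flat}
\iint|\nabla E[f^\flat]|^2\approx\iint\rho_{f^\flat}^2\lesssim\iint\Theta_f\lesssim1 .
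\end{equation}
Let $Z=\iint|E[h]|^2\lesssim1$. Since $4\pi\kappa\rho_h=\dv E[h]$, an integration by parts gives
\[
J=\iint\rho_h|E[f^\flat]|\lesssim Z^{1/2}.
\]
Put $P=m^{9/20}+Z^{1/2}\lesssim1$. Proposition \ref{part} gives $\iint\Theta_h\lesssim m^{1/3}P$ and $\int_0^1\cT(h)\,dt\lesssim mP$. Therefore, by \eqref{coul}, \eqref{pt} and \eqref{fish},
\[
Z\lesssim m^{4/13}(m^{4/3}P)^{3/13}(mP)^{5/13}=mP^{8/13}.
\]
Thus $Z\lesssim m$, so that $P\lesssim m^{9/20}$, and we arrive at
\begin{equation}\label{s1}
Z\lesssim m^{5/4},\qquad\iint\Theta_h\lesssim m^{47/60},\qquad\iint h^{17/15}\lesssim m^{137/150}.
\end{equation}
With $\Lambda=m^{-2/3}$ the last bound implies
\begin{equation}\label{high}
\int_0^1\cU(h\,\mathbf 1_{\{h>\Lambda\}})\,dt\lesssim\Lambda^{-2/15}m^{137/150}\log\Lambda\lesssim m^{1+1/450}\log(1/m).
\end{equation}

\step{Step 2 (The force on the truncated part).} Let $g=\beta(h)$ with $\beta(s)=s\Lambda/(s+\Lambda)$. Then $g\le\min\{h,\Lambda\}$ and $I_g\le I_h$. Moreover $g$ solves \eqref{lin} with source
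\[
\varsigma=-\nu\beta''(h)|\nabla_vh|^2+3\nu(h\beta'(h)-\beta(h)),\qquad\iint|\varsigma|\lesssim m .
\]
By \eqref{pt} and \eqref{s1}, $\iint\rho_g^2\lesssim\Lambda^{2/3}m^{47/60}\le m^{1/3}$. So $\iint\rho_g|E[h]|\lesssim m^{1/6+5/8}$. By \eqref{flat}, $E[f^\flat]$ is bounded in $L^2_tL^6_x$, and $\norm{\rho_g}_{6/5}\le m^{2/3}\norm{\rho_g}_2^{1/3}$. Altogether
\begin{equation}\label{force}
\iint\rho_g|E[f]|\lesssim m^{13/18}.
\end{equation}

\step{Step 3 (Intermediate values of $h$).} The bound \eqref{ci} is weak because $h$ may have velocities of size $m^{-1/2}$. Having \eqref{force}, we can remove this loss by working in moving cells. Let $\ell=m^{-1/4}$ and use \eqref{dec} with $\eta=1/\ell$, so that $|u|\lesssim m^{-11/36}$. Take $\chi$ with $\sqrt\chi\in C_c^\infty(\R^6)$ and $\sum_{j\in\mathbb Z^6}\chi(\cdot-j)=1$. Let $\mathcal R_t$ be the linear flow of $(p,-x-\nu p)$, and set
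\[
\chi_j=\chi\big(\ell^{-1}\mathcal R_{-t}(x,p)-j\big),\qquad(\bar x_j,\bar v_j)=\mathcal R_t(\ell j).
\]
The supports of the $\chi_j$ have bounded overlap. On the support of $\chi_j$ we have $|x'|+|v'|\lesssim\ell$, in the notation of Lemma \ref{loc}, and
\[
|\cD\chi_j|\lesssim\ell^{-1}\big(1+|E[f]|+|u|+\eta|v|\big).
\]
So Lemma \ref{loc} applies with $\ell\,\mathfrak m+\mathfrak p\lesssim\mathfrak q_j$, where
\[
\mathfrak q_j=\ell\sum_{t=0,1}\int\chi_jg+\iint_{\operatorname{supp}\chi_j}\Big(\big(\ell+|E[f]|+|u|+\eta|v|\big)g+\ell|\varsigma|\Big).
\]
By \eqref{force} and $\int|v|g\lesssim m^{1/2}$ we have $\sum_j\mathfrak q_j\lesssim m^{3/4}+m^{13/18}+m^{25/36}\lesssim m^{25/36}$. Hence
\[
\sum_j\iint\Theta_{\chi_jg}\lesssim\ell^{-1/3}\Big(\sum_j\mathfrak q_j\Big)^{4/3}\lesssim m^{109/108}.
\]
Also $\sum_j\iint I_{\chi_jg}\lesssim m$. Summing the last inequality of \eqref{pt} over $j$ and using H\"older's inequality, we find $\iint g^{17/15}\lesssim m^{1+1/270}$. Since $h\le2g$ where $h\le\Lambda$,
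\[
\int_0^1\cU\big(h\,\mathbf 1_{\{m^{1/90}<h\le\Lambda\}}\big)\,dt\lesssim m^{1+1/270-1/675}\log\Lambda\lesssim m^{1+1/450}\log(1/m).
\]
Together with \eqref{high}, this proves \eqref{gain}.

\step{Step 4 (Iteration).} Start from $f^\flat=\min\{f_0,B\}$ and $h=(f_0-B)_+$. By \eqref{gain} there is a time $\tau\le U^{1/1000}$ at which $\cU(h\mathbf 1_{\{h>m^{1/90}\}})\le U^{1+1/1000}$. At that time we move $h\mathbf 1_{\{h\le m^{1/90}\}}$ into $f^\flat$, and we repeat with $U$ replaced by $U^{1+1/1000}$. If $U_0$ is small, the times $\tau$ and the increments $m^{1/90}$ both have sum at most $1$. So $f^\flat\le e^{3\nu t}(B+1)$ throughout, and the procedure can be continued. The mass of $h$ tends to zero, hence $f(t)\le e^{3\nu t}(B+1)$ for some $t\le1$. By \eqref{max} this persists.
\end{proof}

Next we show that the smallness assumption is met. When $[W]\le\delta$ on $[0,1]$, take $a=W(t)-tW(1)$ and $u=W(1)$, and do likewise on each $[j,j+1]$. Put $D=\int|\nabla_pf+pf|^2/f$. The identities in the proof of Proposition \ref{Y} give
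\[
\frac d{dt}(\cE+H)=-\nu D+O(\delta\cE).
\]
If $Y(f_0)\le R$ and $[W]_j\le1/n$ for $j<n$, then by Proposition \ref{Y}
\begin{equation}\label{calm}
\sup_{t\le n}Y(f(t))+\int_0^nD\,dt\le C(R),
\end{equation}
with $C(R)$ independent of $n$.

\begin{proposition}\label{relax}
For all $R,\eps>0$ there is $\delta>0$ such that, if $Y(f_0)\le R$, $[W]_j\le\delta$ for $j=0,1,2$, and $\int_0^1D\,dt\le\delta$, then
\[
\min_{0\le t\le1}\norm{f(t)-f_\infty}_1\le\eps,\qquad\sup_{2\le t\le3}\norm{f(t)}_\infty\le e^{9\nu}(\norm{f_\infty}_\infty+1).
\]
\end{proposition}

\begin{proof}
Consider a sequence $f_n$ of such solutions with $\delta\to0$. By Proposition \ref{Y} it is bounded in $L^{17/15}((0,1)\times\R^6)$ and has bounded energy. We show that $f_n\to f_\infty$ in $L^1((0,1)\times\R^6)$. Then $\int_0^1\cU((f_n-\norm{f_\infty}_\infty)_+)\,dt\to0$, and Proposition \ref{eps} completes the proof.

Let $\beta\in C_c^\infty(0,\infty)$ and $\mathcal J_n=\nabla_pf_n+pf_n$. Writing $\beta$ for $\beta(f_n)$, we have
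\begin{multline}\label{ren}
\partial_t\beta+p\cdot\nabla_x\beta+\dv_p\big((E[f_n]-x)\beta\big)\\
=\nu\dv_p(\beta'\mathcal J_n)-\nu\beta''\nabla_pf_n\cdot\mathcal J_n-\dv_x(a\beta)-\dv_p\big((u-\nu a-(v\cdot\nabla)a)\beta\big).
\end{multline}
The right-hand side tends to $0$ in $W^{-1,r}_{\rm loc}$ for some $r>1$, and $E[f_n]\beta$ is bounded in $L^2_{\rm loc}$. We use the averaging lemma of Perthame--Souganidis \cite{PS}: if $g_n$ is bounded in $L^r$, $1<r<\infty$, and $(\partial_t+p\cdot\nabla_x)g_n$ is relatively compact in $W^{-1,r}_{t,x}W^{-k,r}_p$ for some $k$, then the averages of $g_n$ against test functions of $p$ are relatively compact in $L^r_{\rm loc}$. As $\nabla_p\beta(f_n)$ is bounded in $L^2$, the sequence $\beta(f_n)$ itself is locally compact. Hence a subsequence of $f_n$ converges in $L^1$. Since $\int_0^1D\,dt\to0$, the limit is $f=\rho(t,x)\mu(p)$ with $\mu$ the standard Gaussian. Also $E[f_n]\rightharpoonup E[f]$ in $L^2$.

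Pass to the limit in \eqref{ren} and separate the even and odd parts in $p$. The even part says that $\rho$ does not depend on $t$. With $\phi=K*\rho+|x|^2/2\in H^1_{\rm loc}$, the odd part gives
\[
\nabla\gamma(\log\rho)=-\gamma'(\log\rho)\nabla\phi,\qquad\gamma\in C_c^\infty(\R).
\]
By the product rule and density, $\nabla\Gamma(\log\rho,\phi)=(\partial_2\Gamma-\partial_1\Gamma)\nabla\phi$ for all $\Gamma\in C_c^1(\R^2)$. Take $\Gamma(s_1,s_2)=\gamma(s_1+s_2)\chi(s_2/k)$ with $\chi$ a cutoff, and let $k\to\infty$. This shows that $\rho e^\phi$ is constant, so $f$ is a bounded solution of \eqref{equi}. There is only one, because two solutions satisfy
\[
0\le\int(\rho_1-\rho_2)(\log\rho_1-\log\rho_2)=-\int(\rho_1-\rho_2)K*(\rho_1-\rho_2)\le0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{quiet}]
Let $\delta'$ be given by Proposition \ref{relax} for $C(R)$ and $\eps=1$. Take an integer $T>C(R)/\delta'+3$ and $\delta=\min\{\delta',1/T\}$. By \eqref{calm} there is $j\le T-3$ with $\int_j^{j+1}D\,dt\le\delta'$. Then $f(j+3)$ is bounded by a fixed constant, and \eqref{max} gives the result.
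\end{proof}

\section{Moments and hypoelliptic smoothing}

We now prove bounds that do involve
\[
A(f)=1+\norm f_\infty,\qquad M(f)=\int w^{24}f,
\]
but only polynomially. In the next two propositions $A,M,Y$ are evaluated at $f_0$. Note that $Y\lesssim(AM)^C$, and that $\norm{\rho_f}_9\lesssim A(f)M(f)^{1/9}$ by the usual interpolation in $v$. In particular $\norm{E[f]}_\infty\lesssim A(f)M(f)$.

\begin{proposition}\label{mom}
Every solution satisfies
\[
M(f(1))^{1/207}\le e^{-c}M^{1/207}+C(AY\omega)^C,\qquad\sup_{0\le t\le1}M(f(t))\lesssim M+(AY\omega)^C .
\]
\end{proposition}

\begin{proof}
Write $\rho=\rho_f$ and $E=E[f]$, and let $\Pi$ denote any quantity of the form $C(AY\omega)^C$. By \eqref{pt} and \eqref{ci}, $\iint\rho^2\le\Pi$. Hence $\iint\rho|E|\le\Pi$.

Apply Lemma \ref{loc} to $f$ with $\eta=1$, $(\bar x,\bar v)=0$, and a cutoff $\chi(p/R)$ that vanishes for $|p|\le R$ and equals $1$ for $|p|\ge2R$, where $R\ge1$. Then $\mathfrak m\le\Pi/R$ and $\mathfrak p\le\Pi$, so $\iint\rho_{\chi f}^2\le\Pi R^{-1/3}$ by \eqref{pt}. As $\rho\le\rho_{\chi f}+CAR^3$, we get $\iint_{\{\rho>\lambda\}}\rho^2\le\Pi\lambda^{-1/9}$ for all $\lambda\ge1$. Consequently
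\begin{equation}\label{21}
\iint\rho^{21/10}\le\Pi .
\end{equation}

Now take $\eta=\eta_0$ and let $y=(\int w^{24}f)^{1/27}\ge1$. Since $\int w^{23}f\,dp\lesssim A(\int w^{24}f\,dp)^{26/27}$, inequality \eqref{drift} gives
\[
\dot y\le-cy+C\omega^3+CA\norm E_{27}.
\]
By the Hardy--Littlewood--Sobolev and H\"older inequalities,
\[
\norm E_{27}\lesssim\norm\rho_{27/10}\le\norm\rho_{21/10}^{49/69}\norm\rho_9^{20/69}\lesssim A\big(1+\norm\rho_{21/10}\big)y^{20/23}.
\]
Thus $\frac d{dt}y^{3/23}\le-cy^{3/23}+C\omega^3+CA^2(1+\norm\rho_{21/10})$, and we conclude by \eqref{21}.
\end{proof}

In the variables $(x,p)$ with $\eta=\eta_0$, put $\Gamma(t)=\norm{\nabla_x\nabla_pf}_2+\norm{w^{12}\nabla_pf}_2$.

\begin{proposition}\label{smooth}
Every solution satisfies $\norm{f(1)}_{H^1}\le C(AM\omega)^C$. If $f_0\in H^1$, then
\[
\sup_{0\le t\le1}\norm{f(t)}_{H^1}+\int_0^1\Gamma\,dt\lesssim\norm{f_0}_{H^1}+(AM\omega)^C .
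\]
\end{proposition}

\begin{proof}
Let now $\Pi$ stand for $C(AM\omega)^C$. By Proposition \ref{mom}, $\int w^{24}f^2$, $\norm{\rho_f}_4$ and $\norm{E[f]}_\infty$ are at most $\Pi$ on $[0,1]$. Multiplying \eqref{linp} by $w^{24}f$ gives $\iint w^{24}|\nabla_pf|^2\le\Pi$. As $|\nabla_xG|\lesssim|\nabla E[f]|+\omega^3w$, we also have $\norm{(1+|\nabla_xG|)f}_2\le\Pi$. Differentiating the equation, we find
\begin{align*}
(\cD-\nu\Delta_p)\nabla_pf&=-\nabla_xf+O(|\nabla_pf|),\\
(\cD-\nu\Delta_p)\nabla_xf&=-\dv_p(f\nabla_xG)+O(|\nabla_xf|+f).
\end{align*}
Let $X_0,V_0,X_1,V_1$ be the $L^2$ norms of $\nabla_xf$, $\nabla_pf$, $\nabla_p\nabla_xf$, $\nabla_p^2f$ respectively, and let $Q=\int\nabla_xf\cdot\nabla_pf$. Then
\begin{gather*}
\tfrac d{dt}V_0^2+2\nu V_1^2\le CV_0^2+2X_0V_0,\qquad\tfrac d{dt}X_0^2+\nu X_1^2\le CX_0^2+\Pi,\\
\dot Q+\tfrac12X_0^2\le CV_1(X_1+\Pi)+CV_0^2+\Pi .
\end{gather*}
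The first two inequalities give the second assertion. For the first assertion we use the time weights of H\'erau \cite{H}, and set $\mathcal H=ktV_0^2+t^2Q+k't^3X_0^2$. Choose $k'$ small, so that the terms $Ck't^2X_0^2$ are absorbed by $t^2X_0^2/4$. Then choose $k$ large, so that $Ct^2V_1X_1$ is absorbed by $\nu ktV_1^2+\nu k't^3X_1^2$ and $\mathcal H(1)\gtrsim X_0^2+V_0^2$. This gives $\dot{\mathcal H}\le CV_0^2+\Pi$, whence $\mathcal H(1)\le\Pi$.
\end{proof}

These estimates and Theorem \ref{quiet} combine into a Lyapunov function. From now on we write $f_n=f(n)$.

\begin{proposition}\label{lyap}
There is a function $\cV\ge1$ on $\cX\cap H^1$ such that
\[
(|f|_\cX+\norm f_{H^1})^c\lesssim\cV(f)\lesssim(|f|_\cX+\norm f_{H^1})^C,\qquad\EE\,\cV(f_n)\le Ce^{-cn}\cV(f_0)+C .
\]
\end{proposition}

\begin{proof}
By Proposition \ref{Y}, $\EE Y(f_n)\le\lambda^nY(f_0)+C_1$ for all $n$. Let $T,\delta$ be given by Theorem \ref{quiet} for $R=2C_1/(1-\lambda)$. Let $\mathcal Q$ be the event that $[W]_j\le\delta$ for all $j<T$, and put $K_0=2C_1/\mathbb P(\mathcal Q)$. For some $\lambda_1<1$ we have
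\begin{align*}
\EE\big(K_0+Y(f_T)\big)&\le K_0+\tfrac{1+\lambda}2Y(f_0)\le\lambda_1(K_0+Y(f_0))&&\text{if }Y(f_0)\ge R,\\
\EE\,\mathbf 1_{\mathcal Q^c}\big(K_0+Y(f_T)\big)&\le\big(1-\tfrac12\mathbb P(\mathcal Q)\big)K_0+\lambda Y(f_0)\le\lambda_1(K_0+Y(f_0))&&\text{if }Y(f_0)\le R .
\end{align*}
In the second case $A(f_T)$ and $Y(f_T)$ are bounded on $\mathcal Q$. Hence, by \eqref{max}, the function $\cV_0=A^{\beta_0}(K_0+Y)$ satisfies
\[
\EE\cV_0(f_T)\le e^{3\nu T\beta_0}\lambda_1\cV_0(f_0)+C,
\]
and we fix $\beta_0>0$ so that $e^{3\nu T\beta_0}\lambda_1<1$. Iterating Propositions \ref{Y} and \ref{mom} gives
\begin{equation}\label{iter}
M(f_n)^{1/207}\le e^{-cn}M(f_0)^{1/207}+Ce^{Cn}\big(A(f_0)Y(f_0)\Omega_n\big)^C .
\end{equation}
Set $\cV=\cV_0+M^{\beta_1}+\norm f_{H^1}^{\beta_2}$ with $\beta_2\ll\beta_1\ll\beta_0$. By \eqref{iter} and Proposition \ref{smooth},
\[
\EE\cV(f_T)\le\lambda_2\cV(f_0)+C\cV(f_0)^{1/2}
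\]
for some $\lambda_2<1$. In the same way $\EE\cV(f_1)\lesssim\cV(f_0)$. The Markov property completes the proof.
\end{proof}

For later use we record that, with an exponent $C$ independent of $n$,
\begin{equation}\label{poly}
\sup_{t\le n}|f(t)|_\cX+\int_0^n\Gamma\,dt\le C_n\big(\cV(f_0)\Omega_n\big)^C .
\end{equation}

\section{Exponential mixing}

Let $\norm h_w=\int w|h|$. We begin with the propagator $P_{s,t}$ of \eqref{lin}, which is a contraction in $L^1$.

\begin{lemma}\label{doeblin}
Let $|F|\le F_0$ on $[0,1]$. Then $P_{s,t}$ has norm $O(F_0+\omega^3)$ for $\norm\cdot_w$ when $0\le s\le t\le1$, and
\[
\norm{P_{0,1}h}_w\le e^{-c}\norm h_w+C(F_0+\omega^3)\norm h_1 .
\]
For every $R$ there is $\delta>0$ such that $\norm{P_{0,1}h}_1\le(1-\delta)\norm h_1$ whenever $F_0,\omega\le R$, $\int h=0$ and $\norm h_w\le R\norm h_1$.
\end{lemma}

\begin{proof}
The first two assertions follow from \eqref{drift}. For the last one, note that at least half of the mass of $h_+$, and of $h_-$, lies in $\{w\le4R\}$. So it suffices to show that $\norm{P_{0,1}(\delta_z-\delta_{z'})}_1\le2-c_R$ for $z,z'$ in that set.

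We use a coupling by change of measure, as in \cite{GW}. Let $(X,P)$ be the diffusion associated with \eqref{linp}, started from $z$. Solve
\[
\dot y=k+a(t,X+y)-a(t,X),\qquad\dot k=-\frac{6y}{(1-t)^2}-\frac{4k}{1-t},\qquad(y,k)(0)=z'-z .
\]
The pair $(y/(1-t),k)$ solves a linear system with matrix $(1-t)^{-1}\left(\begin{smallmatrix}1&1\\-6&-4\end{smallmatrix}\right)+O(1)$, and the constant matrix has eigenvalues $-1$ and $-2$. So the pair is $O(1-t)$ and $\dot k$ is bounded. The process $(X+y,P+k)$ starts from $z'$ and meets $(X,P)$ at time $1$. It solves the same stochastic equation with the extra drift $\dot k+G(X,P)-G(X+y,P+k)$ in $p$, whose second moment is at most $C_R$. By Girsanov's theorem, the relative entropy of $P_{0,1}\delta_z$ with respect to $P_{0,1}\delta_{z'}$ is at most a constant $C_R'$. By the Bretagnolle--Huber inequality their distance is at most $2-e^{-C_R'}$.
\end{proof}

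For $f,g\in\cX\cap H^1$ write $\cV(f,g)=\cV(f)+\cV(g)$ and
\begin{gather*}
\Psi(f,g)=\norm{f-g}_w^b+\norm{f-g}_1^b\,\cV(f,g)^{1/2},\qquad\Phi(f,g)=\norm{f-g}_1^b+\beta\Psi(f,g),\\
d(f,g)=\min\{1,\Phi(f,g)/\delta_0\}.
\end{gather*}
The small constants $b,\beta,\delta_0$ will be chosen in this order. A coupling is a pair of solutions driven by two copies of $W$. The couplings below can be chosen to depend measurably on the data, so they can be concatenated.

\begin{proposition}\label{contr}
One can choose $b,\beta,\delta_0$, an integer $n_1$ and $\lambda<1$ such that, whenever $d(f_0,g_0)<1$, there is a coupling with $\EE d(f_{n_1},g_{n_1})\le\lambda d(f_0,g_0)$.
\end{proposition}

\begin{proof}
Let $\eps=\norm{f_0-g_0}_1>0$ and $\delta_0\le\beta$. The hypothesis implies $\eps\le\delta_0^{1/b}$ and $\cV(f_0,g_0)\le\eps^{-2b}$. Thus $\eps$ is as small as we wish once $\delta_0$ is small. Let $n$ be an integer, to be fixed after $b$.

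\step{Step 1 (The control).} Let $\chi$ be a smooth cutoff equal to $1$ on the unit ball of $\R^3$. Put $N=\eps^{-\gamma}$ and $K_N=(1-\chi(Nx))K$. We drive $f$ by $W$, and $g$ by $W+\int_0^t\xi$, where
\[
\xi=\nabla\big(\chi(x/N^3)\,K_N*\rho_h\big),\qquad h=g-f .
\]
We switch $\xi$ off if $\norm h_1$ reaches $2\eps$. This feedback defines an adapted process, see the Appendix. The norm $\norm\xi_{C_b^2}$, and the $\ell^2$ norm of the coefficients of $\xi$ in \eqref{h2}, are $O(N^C\eps)$. We fix $\gamma>0$ so small that this is $O(\eps^{1/2})$. By Girsanov's theorem and Pinsker's inequality, the law of $W+\int_0^t\xi$ on $[0,n]$ is within $C_n\eps^{1/2}$ of that of $W$ in total variation. So there is a copy $W'$ of $W$ that equals $W+\int_0^t\xi$ outside an event of that probability. Our coupling consists of the solutions driven by $W$ and $W'$. Let $\mathcal G$ be the event that $W'=W+\int_0^t\xi$ and $\Omega_n\le\eps^{-b}$. For $b\le1/4$ we have
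\begin{equation}\label{fail}
\mathbb P(\mathcal G^c)\le C_n\eps^{2b}.
\end{equation}

\step{Step 2 (Comparison with the linear equation).} On $\mathcal G$, the quantities in \eqref{poly} are at most $C_n\eps^{-Cb}$ for both $f$ and $g$. As long as $\xi$ is on, $h$ solves \eqref{lin} with path $W$, force $F=E[f]+r$ and source $-r\cdot\nabla_vf$, where
\[
r=E[h]+\xi=-\nabla(K-K_N)*\rho_h-\nabla\big((1-\chi(x/N^3))K_N*\rho_h\big).
\]
We have $\norm{E[h]}_\infty\lesssim\norm{\rho_h}_1^{1/4}\norm{\rho_h}_9^{3/4}$, so $|r|\le1$ if $b$ and then $\eps$ are small. The first term of $r$ has $L^{4/3}$ norm $O(N^{-1/4}\norm h_1)$. The second is $O(N^2\norm h_1)$ and vanishes for $|x|\le N^3$. By the H\"older and Sobolev inequalities,
\[
\norm{w\nabla_pf}_{L^4_xL^1_p}\lesssim\norm{\nabla_pf}_{L^6_xL^2_p}^{3/4}\norm{w^{12}\nabla_pf}_2^{1/4}\lesssim\Gamma,\qquad\norm{w^2\nabla_pf}_1\lesssim\Gamma .
\]
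Therefore $\norm{r\cdot\nabla_vf}_w\lesssim N^{-1/4}\Gamma\norm h_1$. Take $b$ small compared with $\gamma$. By Gronwall's lemma $\norm{h(t)}_1<2\eps$ on $[0,n]$, so $\xi$ is never switched off. By Duhamel's formula and Lemma \ref{doeblin},
\begin{equation}\label{duh}
\norm{h_n-P_{0,n}h_0}_w\le C_n\eps^{1+\gamma/4-Cb}\le\eps^{1+\gamma/8}\quad\text{on }\mathcal G .
\end{equation}

\step{Step 3 (Contraction).} On $\mathcal G$ and on $[j,j+1]$ we have $|F|+\omega_j^3\le F_j:=C(\cV(f_j)\omega_j)^C$. By Lemma \ref{doeblin},
\[
\norm{P_{0,n}h_0}_w\le e^{-cn}\norm{h_0}_w+C\eps\sum_{j<n}e^{-c(n-j)}F_j .
\]
Decrease $b$ so that $\EE F_j^b\lesssim\EE\cV(f_j)^{1/2}$, and fix it. Proposition \ref{lyap} applies to both components of the coupling. With \eqref{duh} it shows that, for $n=n_1$ large,
\begin{equation}\label{psi}
\EE\,\mathbf 1_{\mathcal G}\Psi(f_n,g_n)\le\tfrac12\Psi_0+C_0\eps^b,\qquad\Psi_0=\Psi(f_0,g_0).
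\end{equation}
There are two cases. If $\Psi_0\ge4C_0\eps^b$, the right-hand side is at most $\frac34\Psi_0$, while $\norm{P_{0,n}h_0}_1\le\eps$ and $\eps^b\le\Psi_0$. If $\Psi_0<4C_0\eps^b$, then $\cV(f_0,g_0)$ and $\norm{h_0}_w/\eps$ are bounded. With probability at least $1/2$, $F_0$ is then bounded as well, and Lemma \ref{doeblin} gives
\[
\EE\,\mathbf 1_{\mathcal G}\norm{P_{0,n}h_0}_1^b\le(1-\delta')\eps^b
\]
for a fixed $\delta'>0$. Choose $\beta=\delta'/(2C_0)$. In both cases \eqref{duh} and \eqref{psi} yield, for some $\lambda'<1$ independent of $\delta_0$,
\[
\EE\,\mathbf 1_{\mathcal G}\Phi(f_n,g_n)\le(\lambda'+\eps^{b\gamma/8})\Phi(f_0,g_0).
\]
Finally \eqref{fail} gives $\mathbb P(\mathcal G^c)\le C_n\delta_0^2\,d(f_0,g_0)$. The result follows for $\delta_0$ small.
\end{proof}

\begin{proposition}\label{small}
For every $R$ there are $n_2$ and $p_0>0$ such that, whenever $\cV(f_0,g_0)\le R$ and $n\ge n_2$ is a multiple of $n_1$, there is a coupling with $\EE d(f_n,g_n)\le1-p_0$.
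\end{proposition}

\begin{proof}
Drive both solutions by the same path. Let $\eps>0$, and let $\delta\le\eps$ be given by Proposition \ref{relax} for $\eps$ and the bound in \eqref{calm}. Suppose that $[W]_j\le\min\{\delta,1/(n_2+2)\}$ for $j<n_2+2$. This event has positive probability. By \eqref{calm}, the number of $j<n_2$ such that $\int_j^{j+1}D\,dt>\delta$, for $f$ or for $g$, is less than an integer $k$ that does not depend on $n_2$. Let $Q$ be a large multiple of $n_1$ and set $n_2=Q^{k+1}$. Then one of the intervals $[Q^i,Q^{i+1})$, $1\le i\le k$, contains no such $j$.

By Proposition \ref{relax}, both solutions are bounded by a fixed constant on $[Q^i+2,Q^{i+1}]$. At the beginning of this interval their moments are at most $C_Re^{CQ^i}$, by \eqref{iter}. Put $n'=Q^{i+1}$. If $Q$ is large in terms of $R$, Proposition \ref{mom} shows that the moments are bounded on $[n'-1,n']$ by a constant that depends only on $R$. By Proposition \ref{smooth} the same is true of $\cV(f_{n'},g_{n'})$. Each solution is within $\eps$ of $f_\infty$ at some time in $[n'-1,n']$. By the continuity in Proposition \ref{wp}, and since $f_\infty$ is stationary for $W=0$, both are arbitrarily close to $f_\infty$ in $L^1$ at time $n'$ when $\eps$ is small. The moment bound gives closeness in $\norm\cdot_w$ too. So $d(f_{n'},g_{n'})\le1/2$ for $\eps$ small.

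There are only $k$ possible values of $n'$. Hence $\EE d(f_{n'},g_{n'})\le1-p_0$ for one of them, with $p_0>0$ depending only on $R$. From that time on we use Proposition \ref{contr} when $d<1$ and any coupling when $d=1$. This does not increase $\EE d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Global well-posedness is Proposition \ref{wp}, and the Markov property follows from uniqueness. We now repeat the argument of the weak Harris theorem \cite{HMS}. By Proposition \ref{lyap} there is $K_1$ such that $\EE\cV(f_n,g_n)\le\frac14\cV(f_0,g_0)+K_1$ for all large $n$. Fix such an $n$ for which Proposition \ref{small} holds with $R=4K_1$, and put $\tilde d=(d\,(1+\beta'\cV))^{1/2}$. By the Cauchy--Schwarz inequality,
\[
\big(\EE\tilde d(f_n,g_n)\big)^2\le\EE d(f_n,g_n)\,\big(1+\beta'K_1+\tfrac14\beta'\cV(f_0,g_0)\big).
\]
If $d(f_0,g_0)<1$, we use Proposition \ref{contr}. If $d(f_0,g_0)=1$ and $\cV(f_0,g_0)\le R$, we use Proposition \ref{small}. In the remaining case the last factor is at most $1+\frac12\beta'\cV(f_0,g_0)$. For $\beta'$ small, all three cases give $\EE\tilde d(f_n,g_n)\le\lambda\tilde d(f_0,g_0)$ with a fixed $\lambda<1$. Since $\norm{f-g}_1\le2\tilde d(f,g)$, iteration yields a coupling with
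\begin{equation}\label{final}
\EE\norm{f_{kn}-g_{kn}}_1\le C\lambda^k\cV(f_0,g_0)^{1/2}.
\end{equation}

For $f_0\in\cX$ and $1\le s\le n+1$, Propositions \ref{mom} and \ref{smooth} give $\EE\cV(f(s))\le C|f_0|_\cX^C$. Apply \eqref{final} to the laws of two solutions at two such times. We see that the law of $f(t)$ is Cauchy as $t\to\infty$ for the Wasserstein distance on $L^1$. It converges at the stated rate to a measure $\pi$ that does not depend on $f_0$.

The sets $\{|f|_\cX+\norm f_{H^1}\le R\}$ are compact in $L^1$. By Proposition \ref{lyap} and lower semicontinuity, $\int(|f|_\cX+\norm f_{H^1})^c\,d\pi<\infty$. For bounded continuous $\varphi$, the map $f_0\mapsto\EE\varphi(f(t))$ is continuous on each of these sets by Proposition \ref{wp}, and their complements have uniformly small probability at integer times. So we may pass to the limit in the semigroup identity, and $\pi$ is stationary. Any stationary measure on $\cX$ equals $\pi$, since the law of every solution converges to $\pi$.
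\end{proof}

\appendix
\section{Some facts on the Cauchy problem}

\begin{proposition}\label{wp}
Let $W$ be a path with $[W]_j<\infty$ for all $j$. For every $f_0\in\cX$ the problem \eqref{vpfp} has a unique global solution. If the data converge in $L^1$ with $|f_0|_\cX$ bounded, and the paths converge in $C([0,n];C_b^1)$ with $\Omega_n$ bounded, then the solutions converge in $C([0,n];L^1)$.
\end{proposition}

\begin{proof}
Let $f,g$ be solutions with the same path and with additional forces $\xi,\xi'$, and let $h=f-g$. Multiply the equation for $h$ by $w^8h$. This is legitimate by the commutator lemma of DiPerna--Lions \cite{DL}. We have
\[
\norm{E[h]}_6\lesssim\norm{\rho_h}_2\lesssim\norm{w^4h}_2,
\]
and $\int w^8f^2dp$ is bounded in $L^1_x\cap L^{3/2}_x$ in terms of $|f|_\cX$. Absorbing $\nabla_ph$ into the diffusion, we get
\begin{equation}\label{stab}
\frac d{dt}\norm{w^4h}_2^2\le C\norm{w^4h}_2^2+C\norm{\xi-\xi'}_\infty^2,
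\end{equation}
where $C$ depends on $|f|_\cX$, $|g|_\cX$, the path and the size of $\xi,\xi'$. This gives uniqueness and continuity in the data.

For Schwartz data and smooth paths, iterate the linear problem \eqref{lin} with $F$ the field of the previous iterate. By \eqref{max}, \eqref{drift} and $\norm{E[f]}_\infty\lesssim A(f)M(f)$, the iterates are bounded in $\cX$ on a time interval that depends only on $|f_0|_\cX$ and the path. They converge by the computation leading to \eqref{stab}. On the same interval they are bounded in every weighted Sobolev space, by induction on the order $k$. Indeed, after an integration by parts in $v$, the commutator terms are controlled by $\norm{\nabla^jE}_6$ times a weighted $L^3_xL^2_v$ norm of the derivatives of order $k-j$, for $1\le j\le k$. As $\norm{\nabla E}_6\lesssim\norm\rho_6$ is already bounded, these products are linear in the norms of order $k$. Thus the solution is in the Schwartz class, and it is global by \eqref{max} and Propositions \ref{Y} and \ref{mom}.

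For a fixed Schwartz datum and a convergent sequence of paths as in the statement, Propositions \ref{mom} and \ref{smooth} and equation \eqref{linp} show that the solutions are relatively compact in $C([0,n];L^1)$. Every limit is a solution, hence the whole sequence converges. General data are reached by \eqref{stab}.
\end{proof}

Since $\norm h_1\lesssim\norm{w^4h}_2$, estimate \eqref{stab} also shows that $\xi\mapsto g$ is Lipschitz from $L^\infty(0,\tau;C_b^2)$ to $C([0,\tau];L^1)$, on bounded sets, with constant $O(\tau^{1/2})$. The feedback in Proposition \ref{contr} is bounded and Lipschitz from densities in $L^1$ to $C_b^2$. So the controlled equation is solved by the contraction principle on successive short intervals, and its solution is adapted.

\end{document}
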